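\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath,enumerate}
\numberwithin{equation}{subsection}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{note}[lemma]{Note}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\UU}{\mathbf{U}}
\newcommand{\Q}{\mathrm{Q}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Quasi-finiteness of current algebras\\ and\\ the associated variety of Zhu's algebra}
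\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $V$ be a vertex operator algebra for which $V/C_2(V)$ is a finitely generated algebra. The surjection from $V/C_2(V)$ onto the associated graded algebra of Zhu's algebra is shown to have nilpotent kernel. This proves a conjecture of Arakawa, without its hypotheses that $V$ be simple and of CFT type. Hence the two algebras have the same order of growth. In particular, for such $V$, the theorem of Matsuo, Nagatomo and Tsuchiya that $C_2$-finiteness implies quasi-finiteness of the current algebra is an equivalence.
\end{abstract}

\section*{Introduction}

Let $V=\bigoplus_{r\geq -m}V[r]$ be a vertex operator algebra over $\CC$ with finite-dimensional weight spaces. Its current algebra $\UU$ has a sequence of canonical quotient modules $\Q_n=\bigoplus_d\Q_n(d)$, and it is called quasi-finite when all the spaces $\Q_n(d)$ are finite-dimensional. Matsuo, Nagatomo and Tsuchiya proved that $\UU$ is quasi-finite if Zhu's Poisson algebra $\pp=V/C_2(V)$ is finite-dimensional (\cite[Theorem 9.2.1]{MNT}). They deduced that the exhaustive $V$-modules then form the module category of a finite-dimensional algebra.

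Their proof bounds $\UU$ from above by a Poisson algebra built from $\pp$. At the lowest level, where $\Q_0(0)$ is Zhu's algebra $A(V)$, the bound is the surjection
\[
\eta:\pp\longrightarrow\gr A(V).
\]
The question is how much is lost in this bound. The map $\eta$ is not always injective, the $E_8$ lattice being an example (\cite{GG}). Arakawa conjectured that $\eta$ nevertheless induces an isomorphism of varieties when $V$ is simple, of CFT type and finitely strongly generated (\cite[Conjecture 1]{Ar}). The last condition means that $\pp$ is a finitely generated algebra.

Several cases are known. Arakawa \cite{Ar} treated the admissible affine vertex algebras, and Song and Zeng \cite{SZ} showed that $\eta$ is bijective for classically free $V$. Liu \cite{Liu} derived $C_2$-finiteness from rationality for finitely strongly generated $V$ of CFT type whose irreducible modules are $C_1$-cofinite. Dong, Ren, Xu and Zhu \cite{DRXZ} proved that a simple unitary $V$ is $C_2$-finite if the class $[\omega]$ of the conformal vector is algebraic in $A(V)$. The closest result is due to Dong, Gao, Ren and Zhu \cite{DGRZ}, who proved Arakawa's conjecture under the additional assumption that $[\omega]$ is algebraic. They thereby obtained the equivalence of $\dim A(V)<\infty$ and $\dim\pp<\infty$ for simple, finitely strongly generated $V$ of CFT type. Algebraicity of $[\omega]$ allows only finitely many lowest conformal weights.

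\vskip2ex

In this paper we prove the conjecture in full and for a larger class of algebras: {\it the kernel of $\eta$ is nilpotent whenever $\pp$ is finitely generated\/} (Theorem \ref{main}). Nothing is assumed about $[\omega]$, and $V$ need be neither simple nor of CFT type. It follows that the order of growth of $A(V)$ equals the Krull dimension of $\pp$ (Corollary \ref{growth}). The case of dimension zero gives the converses of both results of \cite{MNT} quoted above (Corollary \ref{converse}).

We have not been able to remove the finite generation of $\pp$. Thus we do not settle whether quasi-finiteness alone, or rationality alone, implies $C_2$-finiteness.

\vskip2ex

As in \cite{DGRZ}, we start from a character $\chi$ of $\pp$ and try to deform it into a functional which annihilates Zhu's relations. As in \cite{DRXZ}, we use weighted traces which annihilate these relations only in a limit. Our traces are taken on the module generated by $\chi$ in the full dual space. This module is filtered but not graded, so the traces depend on a splitting and are only approximately cyclic. To control the error without unitarity, we construct an inner product on the module by evaluating correlation functions at $K$ points of a circle. Modes then act as sums of operators on $K$ separate tensor factors, and an elementary inequality for such sums (Lemma \ref{basic}) bounds them in mean square, uniformly in $K$.

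\vskip2ex

The paper has two parts. Part I concerns vertex algebras with finitely many strong generators of positive weight and uses no conformal vector. Section 1 constructs an inner product on such an algebra, and Section 2 transfers it to the module generated by a character. Section 3 proves the mean square estimate, and Section 4 applies it to traces (Theorem \ref{torsion}). Part II returns to vertex operator algebras. Section 5 removes the positivity of the weights, and Section 6 contains the main theorem and its consequences.

\part{Traces attached to a character}

\section{Inner products on a vertex algebra}

In this section, we construct an inner product for which the modes of a vector of weight $\Delta$ have size at most $\lambda^\Delta$, where $\lambda$ is a polynomial function of the weight on which they act.

\subsection{Preliminaries}

All vector spaces are over $\CC$. We write $Y(u,z)=\sum_nu_{(n)}z^{-n-1}$ and $Tu=u_{(-2)}\vac$. In a graded vertex algebra, $\Delta(u)$ denotes the weight of a homogeneous vector, so that $\Delta(u_{(n)}v)=\Delta(u)+\Delta(v)-n-1$.

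\begin{definition}
A graded vertex algebra $W=\bigoplus_{L\geq0}W[L]$ is {\it of positive type\/} if there is a finite set $S$ of homogeneous vectors of positive weight such that $W$ is spanned by the vectors $x_1\cdots x_s\vac$, where $s\geq0$ and each $x_i$ has the form $a_{(-m-1)}$ with $a\in S$ and $m\geq0$.
\end{definition}

We fix $W$ and $S$ throughout Part I. An operator $x=a_{(-m-1)}$ as above is a {\it letter}, and it is {\it derived\/} if $m\geq1$. A sequence $X=x_1\cdots x_s$ of letters is a {\it word}. We put $G(a_{(-m-1)})=\Delta(a)$ and $G(X)=\sum_iG(x_i)$. A word $X$ raises weights by at least $G(X)$. The {\it size\/} of a linear combination is the sum of the absolute values of its coefficients.

\begin{lemma}\label{expand}
Let $X=a^1_{(-m_1-1)}\cdots a^s_{(-m_s-1)}$ be a fixed word and let $u=X\vac$. The map $u_{(n)}:W[L]\to W[L']$ is a sum $u'_{(n)}+u''_{(n)}$ with the following properties.
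\begin{enumerate}[\rm(1)]
\item $u'_{(n)}$ is a combination of words $X'$ with $G(X')=G(X)$, of size bounded by a polynomial in $|n|$. Moreover $u'_{(-1)}=X$.
\item $u''_{(n)}$ is a combination, of size bounded by a polynomial in $L+L'$, of products of one mode of each $a^i$. Each product contains a mode with nonnegative index, and all such modes stand to the right of the letters.
\end{enumerate}
\end{lemma}
\begin{proof}
The field $Y(u,z)$ is the normally ordered product of the fields $\partial^{m_i}Y(a^i,z)/m_i!$. Expand it, and let $u'_{(n)}$ collect the terms made of letters only. The coefficients are polynomials in the indices of the modes. In $u'_{(n)}$ these indices are $O(|n|+1)$. Any other term which is nonzero on $W[L]$ passes only through weights between $0$ and $\max(L+G(X),L')$, so its indices are $O(L+L'+1)$.
\end{proof}

\subsection{A family of norms}

For $\lambda\geq1$ we define a Hilbert norm on $W[L]^*$ by
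\[
|\psi|_\lambda^2=\sum_X\lambda^{-2G(X)}|\psi(X\vac)|^2 ,
\]
where $X$ runs over the finitely many words which raise weights by $L$. Write $\psi A$ for the composite $\psi\circ A$. Separating the first letter gives
\begin{equation}\label{rec}
|\psi|_\lambda^2=\sum_x\lambda^{-2G(x)}|\psi x|_\lambda^2\qquad(L\geq1).
\end{equation}
For $A:W[L]\to W[L']$, let $|A|_\lambda$ be the norm of the map $\psi\mapsto\psi A$. By (\ref{rec}), every letter satisfies $|x|_\lambda\leq\lambda^{G(x)}$.

\begin{lemma}\label{nonneg}
There is a polynomial $p$ such that $|a_{(k)}|_\lambda\leq p(N)\lambda^{\Delta(a)-1}$ on $W[L]$ whenever $a\in S$, $k\geq0$, $L+\Delta(a)\leq N$ and $\lambda\geq p(N)$.
\end{lemma}
\begin{proof}
We use induction on $N$ and determine $p$, which will be increasing, at the end. We may assume $L\geq1$ and $k<N$, since otherwise the map is zero. By (\ref{rec}) and the triangle inequality,
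\[
|\psi a_{(k)}|_\lambda\leq
\Bigl(\sum_x\lambda^{-2G(x)}|\psi xa_{(k)}|_\lambda^2\Bigr)^{1/2}
+\sum_x\lambda^{-G(x)}\bigl|\psi[a_{(k)},x]\bigr|_\lambda ,
\]
where $x$ runs over the $O(N)$ letters which raise weights by at most $L$. By induction and (\ref{rec}), the first term is at most $p(N-1)\lambda^{\Delta(a)-1}|\psi|_\lambda$.

For $x=b_{(-m-1)}$ we have $[a_{(k)},x]=\sum_{j\geq0}\binom kj(a_{(j)}b)_{(k-m-1-j)}$. Write once and for all each of the finitely many nonzero vectors $a_{(j)}b$ as a combination of vectors $X\vac$ of the same weight. Then $G(X)\leq\Delta(a)+\Delta(b)-1$. Expand their modes by Lemma \ref{expand}. The commutator acts on a space of weight at most $L-\Delta(b)$. So if a nonnegative mode of $a'\in S$ acts on $W[L_1]$ in this expansion, then
\[
L_1+\Delta(a')\leq L-\Delta(b)+G(X)\leq N-1 .
\]
By induction its norm is at most $\lambda^{\Delta(a')}$. Hence the second term is at most $p_0(N)\lambda^{\Delta(a)-1}|\psi|_\lambda$, where the polynomial $p_0\geq1$ only counts terms and coefficients and does not depend on $p$. Take $p(N)=\sum_{n=0}^Np_0(n)$.
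\end{proof}

\begin{corollary}\label{lower}
Fix integers $M$ and $s$. There is a polynomial $p$ such that, for maps $W[L]\to W[L']$ and $\lambda\geq p(L+L')$, the following hold.
\begin{enumerate}[\rm(1)]
\item If the word $X$ raises weights by at most $M$ and $u=X\vac$, then $|u''_{(n)}|_\lambda\leq p(L+L')\lambda^{G(X)-1}$.
\item If the words $X,X'$ have length at most $s$ and differ by a permutation of letters, then $|X-X'|_\lambda\leq p(L+L')\lambda^{G(X)-1}$.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (1) follows from Lemmas \ref{expand} and \ref{nonneg}. In (2), the difference is a sum of at most $s^2$ terms $X_1[x,y]X_2$. Expand $[x,y]$ by the commutator formula as above. This gives modes of vectors $X_3\vac$ with $G(X_3)\leq G(x)+G(y)-1$, to which the same two lemmas apply.
\end{proof}

\subsection{Choice of the inner product}

Fix a positive common multiple $M$ of the weights of the elements of $S$, and put
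\[
W_{\leq M}=\bigoplus_{L\leq M}W[L],\qquad
\hat a=(a_{(-1)})^{M/\Delta(a)}\vac\in W[M]\quad(a\in S).
\]
Let $\lambda(L)=(L+2)^C$, and give $W[L]^*$ the norm $\|\psi\|=|\psi|_{\lambda(L)}$. We choose $C$ so large that $\lambda(L)$ dominates, for all $L\geq0$, the finitely many polynomials in the next proof. These do not depend on $C$. Note that
\begin{equation}\label{ratio}
1\leq\bigl(\lambda(L')/\lambda(L)\bigr)^{L+2}\leq e^{C(L'-L)}\qquad(L\leq L').
\end{equation}

From now on, $c>1$ denotes a constant which may increase from line to line, and $\lesssim$ denotes an inequality up to a constant factor. Constants may depend on $W$, $M$, $C$ and on fixed vectors and characters. They never depend on $L$, on mode or summation indices, or on the parameters $K$ and $d_0$ introduced later.

\begin{proposition}\label{norm}
These norms have the following properties, where $\psi\in W[L]^*$.
\begin{enumerate}[\rm(1)]
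\item For homogeneous $u\in W_{\leq M}$, the map $u_{(n)}:W[L]\to W[L']$ has norm $\lesssim c^{|n|}\min(\lambda(L),\lambda(L'))^{\Delta(u)}$.
\item If $L\geq1$, then $\|\psi\|^2\leq\sum_x\lambda(L)^{-2G(x)}\|\psi x\|^2$.
\item We have
\[
\lambda(L)^{2M}\|\psi\|^2\lesssim\|\psi\|^2+\sum_{a\in S}\|\psi\hat a_{(-1)}\|^2
+\sum_{a\in S}\sum_{m\geq1}\lambda(L)^{2M-2\Delta(a)}\|\psi a_{(-m-1)}\|^2 .
\]
\end{enumerate}
\end{proposition}
\begin{proof}
(1) We may assume $u=X\vac$. Put $\lambda=\lambda(\max(L,L'))$. Lemma \ref{expand}(1) and Corollary \ref{lower}(1) give $|u_{(n)}|_\lambda\lesssim c^{|n|}\lambda^{\Delta(u)}$. Since $|L-L'|\leq|n|+M+1$, the inequality (\ref{ratio}) shows that passing to the norms $\|\cdot\|$, and replacing $\lambda$ by the minimum, costs a factor $\lesssim c^{|n|}$.

(2) This follows from (\ref{rec}), because $|\cdot|_\lambda$ decreases as $\lambda$ increases.

(3) Put $s=M|S|$ and $\lambda=\lambda(L)$. The claim is trivial for $L\leq sM$. For larger $L$, apply (\ref{rec}) repeatedly, stopping after a derived letter or after $s$ letters. This writes $\|\psi\|^2$ as a sum of $O(L)$ terms $\lambda^{-2G(X)}|\psi X|_\lambda^2$.

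If $X$ ends with a derived letter $y$, move $y$ to the front. Otherwise some $a_{(-1)}$ occurs at least $M$ times in $X$. In that case move $M/\Delta(a)$ copies of it to the front and replace their product by $\hat a_{(-1)}$. By Corollary \ref{lower}, up to an error at most $p(L)\lambda^{-1}\|\psi\|$ with $p$ a polynomial, the quantity $\lambda^{-G(X)}|\psi X|_\lambda$ is bounded in the two cases by
\[
\lambda^{-G(y)}\|\psi y\|\qquad\hbox{and}\qquad\lambda^{-M}\|\psi\hat a_{(-1)}\| ,
\]
respectively. Each $y$ and each $\hat a$ arises from a bounded number of words. After squaring and summing, the errors contribute at most $\frac12\|\psi\|^2$ by the choice of $C$.
\end{proof}

\section{The module generated by a character}

We attach a filtered module to a character of $W$ and embed it in a tensor product of Hilbert spaces.

\subsection{The filtration}

\begin{definition}
A {\it character\/} of a vertex algebra is a linear functional $\chi$ such that $\chi(\vac)=1$, $\chi(u_{(-1)}v)=\chi(u)\chi(v)$, and $\chi(u_{(n)}v)=0$ for $n\leq-2$.
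\end{definition}

Thus the characters of $W$ are the algebra homomorphisms $W/C_2(W)\to\CC$. Fix one of them, $\chi$. For $u\in W$ and $n\in\ZZ$, define an operator on the full dual $W^*$ by $u[n]w=wu_{(n-1)}$. The commutator formula reads
\begin{equation}\label{comm}
v[m]u[n]-u[n]v[m]=\sum_{j\geq0}\binom{n-1}j(u_{(j)}v)[n+m-1-j].
\end{equation}
Let $\E_d$ be the span of the functionals $u^1[n_1]\cdots u^s[n_s]\chi$ with $u^i\in W$, $n_i\geq1$ and $\sum_in_i\leq d$. In particular, $\E_d=0$ for $d<0$. Put $\E=\bigcup_d\E_d$. We say that an operator $X$ on $\E$ has {\it order $n$\/} if $X\E_d\subset\E_{d+n}$ for all $d$.

\begin{lemma}\label{filt}
The operator $u[n]$ has order $n$, and $u[0]-\chi(u)$ has order $-1$. The space $\gr\E$ is spanned by the images of $\chi$ under monomials in the commuting operators induced by $a[n]$, where $a\in S$ and $n\geq1$. In particular, $\sum_dq^d\dim\E_d<\infty$ for $0<q<1$.
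\end{lemma}
\begin{proof}
For $n\geq1$ the first claim holds by definition. For $n\leq0$, the operator $u[n]-\delta_{n,0}\chi(u)$ kills $\chi$. Induction on $s$ using (\ref{comm}) shows that it has order $n-1$.

Consequently $u[n]$ induces an operator of degree $n$ on $\gr\E$, which is zero for $n<0$ and a scalar for $n=0$. These operators commute by (\ref{comm}). The operator $(u_{(-1)}v)[n]$ induces $\sum_{i=0}^nu[i]v[n-i]$, and $(Tu)[n]=(1-n)u[n-1]$ induces zero. Since $W$ is spanned by the vectors $X\vac$, the operators coming from $S$ suffice. Hence $\dim\E_d/\E_{d-1}$ is at most the number of partitions of $d$ in $|S|$ colours.
\end{proof}

\begin{note}
Modules generated inside the full dual by functionals vanishing on $C_2$ were used by Li \cite{Li1} and Miyamoto \cite{Mi}.
\end{note}

\subsection{Evaluation at points of a circle}

Let $K$ be a large integer, which will eventually tend to infinity. We put
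\[
\sigma=(\log K)^2,\quad R=\sigma K,\quad\beta=\sigma/K,\quad q=e^{-\beta},\quad
\epsilon=e^{2\pi\sqrt{-1}/K},\quad z_j=R\epsilon^j ,
\]
where $j\in\ZZ/K\ZZ$. If $|i-j|$ denotes the cyclic distance, then $|z_i-z_j|\geq4\sigma|i-j|$.

Let $w\in\E$ and $v_1,\ldots,v_K\in W$. For large $N$, locality allows us to permute the fields in
\[
\prod_{i<j}(y_i-y_j)^N\,w\bigl(Y(v_1,y_1)\cdots Y(v_K,y_K)\vac\bigr).
\]
Moving the $i$-th field to the right shows that no negative powers of $y_i$ occur. Moving it to the left shows that the powers of $y_i$ are bounded, because $w(v_i)_{(n)}=0$ for $n\ll0$ by Lemma \ref{filt}. So this series is a polynomial. Divide it by $\prod_{i<j}(y_i-y_j)^N$ and evaluate at $y_j=z_j$. The result defines a functional $\widetilde w$ on $W^{\otimes K}$.

The map $w\mapsto\widetilde w$ is injective. Indeed, the values of $\widetilde w$ on the vectors $T^kv\otimes\vac\otimes\cdots\otimes\vac$ are the derivatives at $z_1$ of the polynomial $w(e^{yT}v)$. We identify $w$ with $\widetilde w$.

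Let $u_{l,j}$ be the transpose of $u_{(l)}$ acting on the $j$-th factor of $W^{\otimes K}$. By a {\it kernel\/} we mean a rational function $f$ with poles only at the $z_j$ and at infinity. Write its Laurent expansions as $\sum_lf_{l,j}(z-z_j)^l$ and $\sum_lf_{l,\infty}z^l$. We define an operator on $\E$ by
\[
u(f)=\sum_lf_{l,\infty}\,u[l+1].
\]
The sum is finite on each $\E_d$, and $u(f)$ has order $n$ if $f=O(z^{n-1})$ at infinity.

\begin{lemma}\label{residue}
On $\E$ we have $u(f)=\sum_j\sum_lf_{l,j}\,u_{l,j}$.
\end{lemma}
\begin{proof}
Repeat the construction above with an additional field $Y(u,z)$ on the left. This gives a rational function of $z$ with poles at the $z_j$ and at infinity. Its expansion at infinity is $\sum_l(wu_{(l)})(v_1\otimes\cdots\otimes v_K)z^{-l-1}$. Its expansion at $z_j$ is $\sum_l(u_{l,j}w)(v_1\otimes\cdots\otimes v_K)(z-z_j)^{-l-1}$, because $Y(u_{(l)}v,y)$ is the coefficient of $(z-y)^{N-l-1}$ in the Taylor expansion of $(z-y)^NY(u,z)Y(v,y)$. Multiply by $f$ and apply the residue theorem.
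\end{proof}

\subsection{Rapid decay}

A functional $w$ on $W^{\otimes K}$ has components $w_{\mathbf L}\in W[L_1]^*\otimes\cdots\otimes W[L_K]^*$. We give these spaces the tensor products of the inner products of Section 1. Let $\D$ be the space of functionals for which $\|w_{\mathbf L}\|$ decreases faster than every power of $|\mathbf L|=\sum_jL_j$, with the norm $\|w\|^2=\sum_{\mathbf L}\|w_{\mathbf L}\|^2$. Let $\lambda_j$ be the operator which multiplies $w_{\mathbf L}$ by $\lambda(L_j)$.

Let $u\in W_{\leq M}$ be homogeneous. By Proposition \ref{norm}(1), the operator $u_{l,j}$ and its adjoint preserve $\D$, and
\begin{equation}\label{site}
\|u_{l,j}w\|+\|u_{l,j}^*w\|\lesssim c^{|l|}\|\lambda_j^{\Delta(u)}w\|.
\end{equation}
For a fixed kernel, $|f_{l,j}|\sigma^l$ is bounded as $l\to\infty$. So for large $K$ the series in Lemma \ref{residue} and its adjoint series converge in norm on each vector of $\D$.

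\begin{lemma}\label{decay}
For large $K$ we have $\E\subset\D$.
\end{lemma}
\begin{proof}
For $n\geq1$, the operator $a[n]=a(z^{n-1})$ is a finite combination of the $a_{l,j}$. By Lemma \ref{filt}, it therefore suffices to prove $\chi\in\D$. Lemma \ref{residue} with the kernel $(z-z_j)^{-m-1}$ gives
\[
a_{-m-1,j}\chi=\delta_{m,0}\chi(a)\chi-\sum_{i\neq j}\sum_{l\geq0}\binom{-m-1}l(z_i-z_j)^{-m-l-1}a_{l,i}\chi .
\]
Given $\mathbf L\neq0$, choose $j$ with $L_j$ maximal. Apply Proposition \ref{norm}(2) in the $j$-th factor of $\chi_{\mathbf L}$ and substitute this identity. The term containing $a_{l,i}$ involves a component of $\chi$ of total weight $|\mathbf L|-m-l-1$. On it, $a_{l,i}$ has norm $\lesssim c^l\lambda(L_i)^{\Delta(a)}\leq c^l\lambda(L_j)^{\Delta(a)}$. With $b_n=\max_{|\mathbf L|\leq n}2^{|\mathbf L|}\|\chi_{\mathbf L}\|$, we obtain
\[
2^{|\mathbf L|}\|\chi_{\mathbf L}\|\lesssim
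\Bigl(\frac1{\lambda(L_j)}+\sum_{i\neq j}\sum_{m,l\geq0}\Bigl(\frac c{\sigma|i-j|}\Bigr)^{m+l+1}\Bigr)b_{|\mathbf L|-1}
\lesssim\Bigl(\frac1{\lambda(L_j)}+\frac{\log K}\sigma\Bigr)b_{|\mathbf L|-1}.
\]
Since $L_j\geq|\mathbf L|/K$, the sequence $b_n$ is eventually constant for each large $K$.
\end{proof}

\section{Mean square estimates}

The space $\E$ now has an inner product, which depends on $K$. We will show that modes are bounded on average over $\E$, uniformly in $K$.

\subsection{Operators of negative order}

Let $P_d$ be the orthogonal projection onto $\E_d$. Put $\Pi_d=P_d-P_{d-1}$ and $Z=\sum_dq^d\Tr\Pi_d$. For a linear map $X$ from $\E$ to the completion of $\D$, we set
\begin{equation}\label{qnorm}
\|X\|_q^2=\frac1Z\sum_dq^d\|X\Pi_d\|_\HS^2=\frac{1-q}Z\sum_dq^d\|XP_d\|_\HS^2 ,
\end{equation}
where $\|\cdot\|_\HS$ is the Hilbert--Schmidt norm. The quantity to be estimated is
\[
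\mm=\frac1K\sum_j\|\lambda_j^M\|_q^2 .
\]
To know beforehand that $\mm$ is finite, we restrict the last sum in (\ref{qnorm}) to $d\leq d_0$. We use this truncated definition of $\|\cdot\|_q$ until the end of the proof of Proposition \ref{moment}. Note that $\|1\|_q\leq1$.

\begin{lemma}\label{basic}
Let $Y=\sum_jY_j$, where $Y_j$ is the sum of a scalar and the $j$-th summand in Lemma \ref{residue}, for some $u\in W_{\leq M}$ and some kernel. If $Y$ has order $-g$ on $\E$ with $g\geq1$, then
\[
\|Y\|_q^2\leq\frac1{\beta g}\sum_j\|Y_j^*\|_q^2 .
\]
\end{lemma}
\begin{proof}
Since $YP_d=P_{d-g}YP_d$, we have $\|YP_d\|_\HS\leq\|Y^*P_{d-g}\|_\HS$. Hence $q^{-g}\|Y\|_q^2\leq\|Y^*\|_q^2$. For $i\neq j$, the operators $Y_i$ and $Y_j$ act on different tensor factors, so $(Y_i^*w,Y_j^*w)=(Y_jw,Y_iw)$ for $w\in\D$. The cross terms therefore cancel, and
\[
\|Y^*w\|^2-\|Yw\|^2=\sum_j\bigl(\|Y_j^*w\|^2-\|Y_jw\|^2\bigr).
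\]
Thus $(q^{-g}-1)\|Y\|_q^2\leq\sum_j\|Y_j^*\|_q^2$. Finally, $q^{-g}-1\geq\beta g$.
\end{proof}

\begin{note}
This is an inequality of the same kind as the correlation inequalities for equilibrium states; see \cite[Section 5.3]{BR}.
\end{note}

\subsection{Substitutes for the modes}

Put $\phi(z)=(z/R)^K-1$, and let $\Gamma_j$ be the circle $|z-z_j|=\sigma$. For $z=z_j(1+t/K)$ with $|t|\leq1$ we have $|\phi(z)-t|\leq e-2$. Hence $|\phi|\geq1/4$ on $\Gamma_j$, and $|\phi|\leq2$ on and inside $\Gamma_j$.

For $n\leq0$, the function $z^{n-1}$ is not a kernel, so we replace it. For any $n\in\ZZ$, let $r\geq0$ be the least integer with $n-1+rK\geq0$, and put
\[
f_n(z)=z^{n-1}(z/R)^{rK}\phi(z)^{-r},\qquad u\{n\}=u(f_n).
\]
Then $u\{n\}$ has order $n$, and $u\{n\}-u[n]$ has order $n-K$.

Let $t\geq1$ be an integer with $|n|<tK$. Then $r\leq t$ and $|f_n|\leq c^tR^{n-1}$ on each $\Gamma_j$. Also $f_n(\epsilon z)=\epsilon^{n-1}f_n(z)$. By Cauchy's estimate and Lemma \ref{residue},
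\begin{equation}\label{fourier}
R^{-n}u\{n\}=\sum_{l\geq-t}\gamma_{n,l}\,\frac1K\sum_j\epsilon^{j(n-1-l)}u_{l,j},
\qquad|\gamma_{n,l}|\leq c^t\sigma^{-l-1}.
\end{equation}
For $-K<n\leq0$, the residue of $f_n$ at $z_j$ is $z_j^n/K$, so $\gamma_{n,-1}=1$. If $n$ runs over $K$ consecutive integers and $u\in W_{\leq M}$, then Parseval's identity and (\ref{site}) give
\begin{equation}\label{parseval}
\sum_n\Bigl\|\frac1K\sum_j\epsilon^{j(n-1-l)}u_{l,j}\Bigr\|_q^2
=\frac1K\sum_j\|u_{l,j}\|_q^2\lesssim c^{|l|}\mm .
\end{equation}

\begin{lemma}\label{simple}
For homogeneous $u\in W_{\leq M}$ we have
\[
\frac1K\sum_j\|u_{-1,j}\|_q^2\lesssim1+\frac{\log K}\sigma\,\mm .
\]
\end{lemma}
\begin{proof}
Let $-K<n\leq0$. The operator $Y=R^{-n}u\{n\}-\delta_{n,0}\chi(u)$ has order $-\max(|n|,1)$. Distribute the scalar equally among the $Y_j$. Then (\ref{fourier}) with $t=1$ and (\ref{site}) give $\sum_j\|Y_j^*\|_q^2\lesssim\mm/K$. Since $\beta K=\sigma$, Lemma \ref{basic} yields $\|Y\|_q^2\lesssim\mm/(\sigma\max(|n|,1))$. Therefore
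\[
\sum_{-K<n\leq0}R^{-2n}\|u\{n\}\|_q^2\lesssim1+\frac{\log K}\sigma\,\mm .
\]
Now solve (\ref{fourier}) for the term $l=-1$ and take $\ell^2$-norms in $n$. By (\ref{parseval}), this term has norm $(K^{-1}\sum_j\|u_{-1,j}\|_q^2)^{1/2}$, while the terms with $l\geq0$ together have norm $\lesssim\sigma^{-1}\mm^{1/2}$.
\end{proof}

\subsection{Derived letters}

\begin{lemma}\label{derived}
For $a\in S$, $\Delta=\Delta(a)$ and $m\geq1$ we have
\[
\frac1K\sum_j\|\lambda_j^{M-\Delta}a_{-m-1,j}\|_q^2\lesssim
c^m\bigl(\sigma^{-m}+K^3e^{-\sigma m/2}\bigr)\mm .
\]
\end{lemma}
\begin{proof}
Fix $j$ and put $r=\lceil m/2\rceil$. Let $g$ be the polar part at $z_j$ of $(z-z_j)^{-m-1}\phi^r$, and consider the kernel $h=\phi^{-r}g$. It is $O(z^{-rK-1})$ at infinity, so $Y=a(h)$ has order $-rK$. Its Laurent coefficients $h_{l,i}$ vanish for $l<-r$, except that $h_{-m-1,j}=1$. Writing $g$ as a Cauchy integral over the circle $|z-z_j|=\sigma/2$, we find $|h|\leq c^m\sigma^{-m-1}/(1+|i-j|)$ on $\Gamma_i$. Thus
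\[
Y=a_{-m-1,j}+Y',\qquad Y'=\sum_i\sum_{l\geq-r}h_{l,i}\,a_{l,i},\qquad
|h_{l,i}|\leq\frac{c^m\sigma^{-m-1-l}}{1+|i-j|}.
\]

We first estimate $Y'$. Since $m+1-r\geq(m+1)/2$, the bounds (\ref{site}) and (\ref{ratio}) give
\[
\|\lambda_j^{M-\Delta}Y'\|_q\lesssim c^m\sigma^{-(m+1)/2}\sum_i\frac{\|\lambda_i^M\|_q+\|\lambda_j^M\|_q}{1+|i-j|}.
\]
By Young's inequality, the average over $j$ of the square of this quantity is $\lesssim c^m\sigma^{-m-1}(\log K)^2\mm=c^m\sigma^{-m}\mm$.

Next we estimate $Y$. Let $\mu=\max_i\lambda_i$, so that $\|Y^*w\|\lesssim c^mK\|\mu^\Delta w\|$ by (\ref{site}). The map $YP_d$ takes values in $\E_{d-rK}$. Choose an orthonormal basis $(w_\alpha)$ of this space which diagonalizes the Hermitian form $\|\mu^{M-\Delta}w\|^2$. Then
\begin{align*}
\|\mu^{M-\Delta}YP_d\|_\HS^2
&=\sum_\alpha\|\mu^{M-\Delta}w_\alpha\|^2\,\|P_dY^*w_\alpha\|^2\\
&\lesssim c^mK^2\sum_\alpha\|\mu^{M-\Delta}w_\alpha\|^2\|\mu^\Delta w_\alpha\|^2
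\leq c^mK^2\|\mu^MP_{d-rK}\|_\HS^2 .
\end{align*}
The last step uses H\"older's inequality $\|\mu^tw\|\leq\|\mu^Mw\|^{t/M}$ for unit vectors and $0\leq t\leq M$. Sum over $d$, and use $\|\mu^M\|_q^2\leq K\mm$ and $q^{rK}=e^{-\sigma r}$. We get $\|\lambda_j^{M-\Delta}Y\|_q^2\lesssim c^mK^3e^{-\sigma m/2}\mm$.
\end{proof}

\subsection{The uniform bound}

\begin{proposition}\label{moment}
For large $K$ we have $\mm\lesssim1$, also without truncation.
\end{proposition}
\begin{proof}
Apply Proposition \ref{norm}(3) in the $j$-th factor, use (\ref{ratio}), and average over $j$. This gives
\[
\mm\lesssim1+\sum_{a\in S}\frac1K\sum_j\|\hat a_{-1,j}\|_q^2
+\sum_{a\in S}\sum_{m\geq1}\frac{c^m}K\sum_j\|\lambda_j^{M-\Delta(a)}a_{-m-1,j}\|_q^2 .
\]
By Lemmas \ref{simple} and \ref{derived},
\[
\mm\lesssim1+\Bigl(\frac{\log K}\sigma+\frac1\sigma+K^3e^{-\sigma/2}\Bigr)\mm .
\]
The bracket tends to zero because $\sigma=(\log K)^2$. The truncated $\mm$ is finite by Lemma \ref{decay}, so it is bounded independently of $d_0$ and of large $K$. Let $d_0\to\infty$.
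\end{proof}

\begin{corollary}\label{modes}
For $u\in W_{\leq M}$ we have $\displaystyle\sum_{n\in\ZZ}q^{|n|/4}R^{-2n}\|u\{n\}\|_q^2\lesssim1$.
\end{corollary}
\begin{proof}
By (\ref{fourier}) and (\ref{parseval}), the terms with $(t-1)K\leq|n|<tK$ contribute $\lesssim c^t\sigma^{2(t-1)}e^{-\sigma(t-1)/4}$. Sum over $t\geq1$.
\end{proof}

\section{Traces and Zhu's relations}

We now carry out Zhu's computation of traces \cite[Section 4.3]{Zhu} on $\E$, keeping track of the error caused by the absence of a grading.

\subsection{Approximate relations}

For an operator $X$ on $\E$, put $\av X=Z^{-1}\sum_dq^d\Tr(\Pi_dX\Pi_d)$ whenever the sum converges absolutely. Adding an operator of order $-1$ to $X$ changes no term of the sum. If $\|X\|_q<\infty$, the sum converges absolutely and $|\av X|\leq\|X\|_q$.

For $u\in W_{\leq M}$ and a fixed integer $i$, define
\[
\Psi_i(u)=\beta^i\av{u[i]}=\beta^i\av{u\{i\}}.
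\]
Lemma \ref{filt}, Corollary \ref{modes} and $\beta R=\sigma^2$ give
\begin{equation}\label{psi}
\Psi_i=0\quad(i<0),\qquad\Psi_0(u)=\chi(u),\qquad|\Psi_i(u)|\lesssim\sigma^{2i}.
\end{equation}
Write $\pi^2/\sin^2\pi z=\sum_{j\geq-2}\kappa_jz^j$. Then $\kappa_{-2}=1$, $\kappa_{-1}=0$, and $\kappa_j=(1+(-1)^j)(j+1)\zeta(j+2)$ for $j\geq0$.

\begin{proposition}\label{periodic}
Let $a,b\in W$ be homogeneous with $\Delta(a)+\Delta(b)<M$, and fix $k\in\ZZ$. Then
\[
\lim_{K\to\infty}\ \sum_{j\geq-2}\kappa_j\Psi_{k-1-j}(a_{(j)}b)=0 .
\]
\end{proposition}
\begin{proof}
For $k<0$, every term vanishes by (\ref{psi}) and $\chi(a_{(-2)}b)=0$. Let $k\geq0$ and $K>k$. Put
\[
x_n=\av{b[k-n]a[n]},\qquad y_n=\av{a[n]b[k-n]}.
\]
In these traces we may replace $a[n]$ and $b[k-n]$ by $A=a\{n\}$ and $B=b\{k-n\}$, since the products change by operators of order $k-K$. Put $N_n=\|A\|_q\|B\|_q$. By Corollary \ref{modes} and the Cauchy--Schwarz inequality,
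\begin{equation}\label{Nn}
\sum_nq^{|n|/4}N_n\lesssim R^k .
\end{equation}

The number $t_{de}=Z^{-1}\Tr(\Pi_dB\Pi_eA\Pi_d)$ vanishes unless $n-k\leq e-d\leq n$, and
\[
x_n=\sum_{d,e}q^dt_{de},\qquad y_n=\sum_{d,e}q^et_{de},\qquad\sum_{d,e}q^{(d+e)/2}|t_{de}|\leq N_n .
\]
In this range, both $q^{d+n/2}$ and $q^{e-n/2}$ equal $q^{(d+e)/2}(1+O(\beta))$. Hence the sums converge absolutely, and
\begin{equation}\label{kms}
q^{n/2}|x_n|+q^{-n/2}|y_n|\lesssim N_n,\qquad|q^{n/2}x_n-q^{-n/2}y_n|\lesssim\beta N_n .
\end{equation}
On the other hand, (\ref{comm}) shows that $x_n-y_n$ equals
\[
\theta(n)=\sum_{j\geq0}\binom{n-1}j\av{(a_{(j)}b)[k-1-j]}.
\]
Combining this with (\ref{kms}), we obtain for $n\geq1$
\begin{align*}
(1-q^n)y_n&=q^n\theta(n)+O(\beta q^{n/2}N_n),\\
(1-q^n)x_{-n}&=-q^n\theta(-n)+O(\beta q^{n/2}N_{-n}).
\end{align*}

The field of $a_{(-2)}b$ is the normally ordered product of $\partial Y(a,z)$ and $Y(b,z)$. Therefore
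\[
\av{(a_{(-2)}b)[k+1]}=\sum_{n\geq1}n(x_{-n}-y_n).
\]
The interchange of the sums over $n$ and $d$ is justified by the bounds on $t_{de}$ and by (\ref{Nn}). Since $\beta nq^{n/2}/(1-q^n)\lesssim q^{n/4}$, another use of (\ref{Nn}) gives
\begin{equation}\label{zhu}
\av{(a_{(-2)}b)[k+1]}+\sum_{n\geq1}\frac{nq^n}{1-q^n}\bigl(\theta(n)+\theta(-n)\bigr)=O(R^k).
\end{equation}

For an integer $j\geq0$, the function $x^{j+1}/(e^x-1)$ has bounded variation on $(0,\infty)$, and its integral is $(j+1)!\,\zeta(j+2)$. Comparison with Riemann sums thus shows that
\[
\beta^{j+2}\sum_{n\geq1}\frac{nq^n}{1-q^n}\left(\binom{n-1}j+\binom{-n-1}j\right)=\kappa_j+O(\beta).
\]
Multiply (\ref{zhu}) by $\beta^{k+1}$ and use (\ref{psi}). The sum in the statement is then $O(\beta\sigma^{2k})=O\bigl((\log K)^{4k+2}/K\bigr)$.
\end{proof}

\subsection{Leading terms of Zhu's relations}

For elements $a,b$ of any vertex algebra $V$ and an indeterminate $\hbar$, put
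\[
a\diamond_\hbar b=\sum_{j\geq-2}\kappa_j\hbar^{j+2}a_{(j)}b\in V\otimes\CC[\hbar].
\]
We can now state the conclusion of Part I. It involves no grading on $V$.

\begin{theorem}\label{torsion}
Let $V$ be a quotient of a vertex algebra of positive type by an ideal which need not be graded. Suppose that a $\CC[\hbar]$-linear combination of elements $a\diamond_\hbar b$ is congruent to $\hbar^kf$ modulo $\hbar^{k+1}$, where $f\in V$. Then $\chi(f)=0$ for every character $\chi$ of $V$.
\end{theorem}
\begin{proof}
Write $V=W/I$, and regard $\chi$ as a character of $W$. The hypothesis lifts to an identity
\[
\sum_i\hbar^{e_i}\,a_i\diamond_\hbar b_i=\hbar^k\tilde f+\hbar^{k+1}g+g',
\]
with homogeneous $a_i,b_i\in W$, a lift $\tilde f$ of $f$, and $g\in W\otimes\CC[\hbar]$, $g'\in I\otimes\CC[\hbar]$. Choose $M$ so that $\Delta(a_i)+\Delta(b_i)<M$ for all $i$ and $W_{\leq M}$ contains all the vectors which occur.

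Apply the functional $\hbar^eu\mapsto\Psi_{k-e}(u)$. All elements of $\E$ vanish on $I$, so $u[n]$ is zero on $\E$ for $u\in I$. By this and (\ref{psi}), the right-hand side gives exactly $\chi(f)$. The left-hand side tends to zero as $K\to\infty$ by Proposition \ref{periodic}.
\end{proof}

\part{Zhu's algebra and quasi-finiteness}

\section{Reduction to positive weights}

In the rest of the paper, $V=\bigoplus_{r\geq-m}V[r]$ is a vertex operator algebra with $m\geq0$ and $\dim V[r]<\infty$, and $\pp=V/C_2(V)$. We show here that Theorem \ref{torsion} applies to $V$ when $\pp$ is finitely generated.

\subsection{Li's filtration}

Let $F^tV$ be the span of the vectors $u^1_{(-k_1-1)}\cdots u^s_{(-k_s-1)}v$ with $k_i\geq0$ and $\sum_ik_i\geq t$. We use the following results of Li \cite[Sections 2--4]{Li2}. The product $u_{(-1)}v$ makes $\gr^FV$ a commutative associative algebra, on which $T$ induces a derivation $\partial$. This differential algebra is generated by $F^0V/F^1V=\pp$. Since the weights are bounded below, $\bigcap_tF^tV=0$.

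It follows that $F^tV\cap V[r]=0$ for large $t$. So homogeneous vectors whose images generate $\pp$ strongly generate $V$. In particular, if $V$ is of CFT type and $\pp$ is finitely generated, then $V$ itself is of positive type.

\subsection{A covering algebra}

\begin{proposition}\label{cover}
If $\pp$ is finitely generated, then $V$ is a quotient of a vertex algebra of positive type.
\end{proposition}
\begin{proof}
Choose a finite set $S_0$ of homogeneous vectors whose images generate $\pp$, and put $k_0=2m+1$. The algebra $\gr^FV$ is spanned by monomials in the variables $\partial^ka$ with $a\in S_0$. Call such a variable {\it shallow\/} if $k<k_0$. All other variables have positive weight. Let $\nu$ be the number of shallow variables of positive weight, let $\ell$ be a positive common multiple of their weights, and put $B=(\nu+1)\ell$.

A monomial of weight at most $2B$ in shallow variables is a product of two monomials of weight at most $B$. To see this, collect its factors of positive weight into as many packets of weight $\ell$ as possible, each packet being a power of one variable. What remains has weight at most $\nu\ell$. As the first factor take $B/\ell$ packets, or all the packets if there are fewer.

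Let $S$ be a homogeneous basis of $\bigoplus_{r\leq B}V[r]$. This space contains $S_0$. Lifting monomials along the filtration $F$, we conclude that for $r\leq2B$ the space $V[r]$ is spanned by the vectors of weight $r$ of the form
\begin{equation}\label{two}
a^1_{(-k_1-1)}\cdots a^s_{(-k_s-1)}b_{(-1)}b'_{(-1)}\vac,\qquad a^i,b,b'\in S,\quad k_i\geq k_0 .
\end{equation}

The rule $(ut^i)_{(n)}(vt^j)=(u_{(n)}v)t^{i+j-n-1}$ makes $V\otimes\CC[t,t^{-1}]$ a vertex algebra graded by the power of $t$; it is obtained by substituting $tz$ for $z$. Setting $t=1$ is a homomorphism to $V$. For $a\in S$, put $\tilde a=at^{\delta(a)}$ with $\delta(a)=2\Delta(a)+k_0\geq1$. Let $\tilde S$ consist of these vectors and $\vac t$, and let $W$ be the span of the words in $\tilde S$ applied to $\vac$.

If all generators in (\ref{two}) are replaced by their tildes, the vector is multiplied by $t^e$ with $e\leq2r+2k_0$. This is because $\delta(a^i)+k_i\leq2(\Delta(a^i)+k_i)$. For $v,v'\in S$, $j\geq0$ and $r=\Delta(v)+\Delta(v')-j-1$, we have
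\[
2r+2k_0\leq\delta(v)+\delta(v')-j-1 .
\]
As $(\vac t)_{(-1)}$ is multiplication by $t$, it follows that $\tilde v_{(j)}\tilde v'\in W$. The nonnegative products involving $\vac t$ vanish.

We claim that $a_{(k)}W[L]\subset W$ for $a\in\tilde S$ and $k\geq0$. Use induction on the sum of $L$ and the weight of $a$, and commute $a_{(k)}$ past the first letter of a word. By what was just proved, the commutator is a combination of modes of vectors $X\vac$. As in the proof of Lemma \ref{nonneg}, the inductive hypothesis applies to each nonnegative mode in their expansions. This proves the claim.

Thus $W$ is the vertex subalgebra generated by $\tilde S$, and it is of positive type. It maps onto $V$ because $S$ generates $V$.
\end{proof}

\section{The Poisson algebra and Zhu's algebra}

\subsection{Nilpotency of the kernel}

Zhu's algebra is $A(V)=V/O(V)$, where $O(V)$ is spanned by the vectors
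\[
a\circ b=\Res_x(1+x)^{\Delta(a)}x^{-2}Y(a,x)b .
\]
Let $A(V)_{\leq r}$ be the image of $\bigoplus_{i\leq r}V[i]$. The maps $V[r]\to A(V)_{\leq r}/A(V)_{\leq r-1}$ induce the surjective homomorphism $\eta:\pp\to\gr A(V)$ of graded Poisson algebras (\cite{Zhu}, \cite[Proposition 3.3]{ALY}).

We recall the exponential change of coordinate (\cite[Section 4.2]{Zhu}, \cite[Sections 1 and 6]{Hu}). There is a linear automorphism $U$ of $V$ such that, for homogeneous $v$, the vector $Uv-v$ has only components of lower weight, and
\[
UY(a,z)b=Y(e^{zL_0}Ua,e^z-1)Ub .
\]
Put $\Theta=U(2\pi\sqrt{-1})^{L_0}$. The substitution $x=e^{2\pi\sqrt{-1}z}-1$ gives
\[
\Theta(a\diamond_1b)=2\pi\sqrt{-1}\;\Theta a\circ\Theta b .
\]
Hence $\Theta$ carries the span of the vectors $a\diamond_1b$ onto $O(V)$.

\begin{theorem}\label{main}
Let $V$ be a vertex operator algebra such that $\pp=V/C_2(V)$ is a finitely generated algebra. Then the kernel of $\eta:\pp\to\gr A(V)$ is a nilpotent ideal. Thus $\eta$ identifies $\operatorname{Specm}\gr A(V)$ with the associated variety $X_V=\operatorname{Specm}\pp$.
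\end{theorem}
\begin{proof}
The kernel is graded. Let $f\in V[r]$ represent one of its elements, so that $f$ is congruent modulo $O(V)$ to a sum of vectors of lower weight. Applying $\Theta^{-1}$ and rescaling, we obtain
\[
f+(\hbox{vectors of weight}<r)=\sum_ia_i\diamond_1b_i
\]
with $a_i$ and $b_i$ homogeneous. For large $N$, apply the linear map which sends a homogeneous $v$ to $\hbar^{N-\Delta(v)}v$. The result is
\[
\hbar^{N-r}f\equiv\sum_i\hbar^{N-\Delta(a_i)-\Delta(b_i)-1}\,a_i\diamond_\hbar b_i\pmod{\hbar^{N-r+1}}.
\]
By Proposition \ref{cover} and Theorem \ref{torsion}, every character of $V$ vanishes on $f$. By the Nullstellensatz, the class of $f$ in $\pp$ is nilpotent. As $\pp$ is Noetherian, the kernel is a nilpotent ideal.
\end{proof}

\subsection{Growth and quasi-finiteness}

\begin{corollary}\label{growth}
Suppose that $\pp$ is finitely generated, and let $D=\dim X_V$. For large $r$, the dimension of $A(V)_{\leq r}$ lies between two positive constant multiples of $r^D$.
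\end{corollary}
\begin{proof}
By Theorem \ref{main}, the graded commutative algebra $\gr A(V)$ has Krull dimension $D$. It is a finite module over the subalgebra generated by its generators of positive weight, since the other generators are algebraic over $\CC$. The claim follows from the theory of Hilbert functions.
\end{proof}

\begin{corollary}\label{converse}
If $\pp$ is finitely generated, then the following conditions are equivalent.
\begin{enumerate}[\rm(a)]
\item $V$ is $C_2$-finite.
\item The current algebra $\UU$ is quasi-finite.
\item The category of exhaustive $V$-modules is $\CC$-linearly equivalent to the category of modules over a finite-dimensional algebra.
\item The single space $\Q_0(0)$ is finite-dimensional.
\item $A(V)$ is finite-dimensional.
\end{enumerate}
\end{corollary}
\begin{proof}
The implications (a)$\Rightarrow$(b)$\Rightarrow$(c) are proved in \cite{MNT}.

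Assume (c). The exhaustive module $\Q_0$ is cyclic, so it is not a directed union of proper submodules. It therefore corresponds to a finitely generated module, and its endomorphism algebra is finite-dimensional. Since $\Q_0(0)$ acts faithfully on $\Q_0$ by right multiplication, (d) follows.

Assume (d). The regular $A(V)$-module is the lowest piece of a nonnegatively graded $V$-module (\cite{Zhu}, \cite{DLM}). On this piece the zero modes act through $\Q_0(0)$, which gives (e).

Finally, (e) and Theorem \ref{main} show that the finitely generated algebra $\pp$ has Krull dimension zero. This is (a).
\end{proof}

\begin{note}
For simple $V$ of CFT type, the implication (e)$\Rightarrow$(a) is due to \cite{DGRZ}.
\end{note}

We close with an application which covers many algebras with transcendental $[\omega]$. Let $V$ be a quotient of the universal affine vertex operator algebra of a simple Lie algebra $\mathfrak g$ at a noncritical level. Then $A(V)=U(\mathfrak g)/J$ for a two-sided ideal $J$, and the filtration of $A(V)$ is induced by the standard filtration of $U(\mathfrak g)$ (\cite{FZ}). Theorem \ref{main} gives the following statement, obtained for simple admissible algebras in \cite{Ar}.

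\begin{corollary}
For every such quotient, $X_V\subset\mathfrak g^*$ is the zero set of $\gr J$.
\end{corollary}

\end{document}
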